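\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}
\newtheorem{prob}{Problem}
\theoremstyle{definition}
\newtheorem{defn}{Definition}
\newtheorem{remark}{Remark}

\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\cok}{cok}
\newcommand\R{\mathbb{R}}
\newcommand\Q{\mathbb{Q}}
\newcommand\Z{\mathbb{Z}}
\newcommand\E{\mathbb{E}}
\newcommand\Prob{\mathbb{P}}
\newcommand\U{\mathcal{U}}
\newcommand\V{\mathcal{V}}
\newcommand\Had{\mathcal{H}}
\newcommand\eps{\varepsilon}

\title{Resonance chambers to every exponential order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Gutekunst, M\'esz\'aros and Petersen proved that the number $R_n$ of chambers of the resonance arrangement satisfies $\log_2R_n\sim n^2$. Recent work of Xie determines $R_n$ up to a relative error $O(n^{-A})$ for every $A$. We give an asymptotic expansion with relative error $O(\eps^n)$ for every $\eps>0$, and we do the same for the number of threshold functions. Both numbers can therefore be computed to this accuracy in polynomial time. We write out all the terms for $R_n$ whose exponential rate exceeds $1/2$; there are infinitely many. The main tool is an entropy estimate for the minors of a random $0/1$ matrix.
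\end{abstract}

\maketitle

\section{Introduction}

Three questions about the vertices of the cube meet in this paper:
\begin{enumerate}
\item how many chambers the resonance arrangement has,
\item how many threshold functions there are, and
\item which vertices lie in the span of $n-1$ random vertices.
\end{enumerate}
Exact answers to (1) and (2) have been reported through $n=11$ \cite{R11,T11}. We answer (3) precisely enough to settle (1) and (2) to every exponential order.

\subsection{Resonance chambers}

The \emph{resonance arrangement} consists of the hyperplanes in $\R^n$ normal to the nonzero $0/1$ vectors. Let $R_n$ be its number of chambers, and let $T_n$ be the number of threshold functions of $n$ variables. The main theorem of Gutekunst, M\'esz\'aros and Petersen \cite{GMP} states that for $n\ge2$,
\[
\frac{n+1}{2^{n+1}}T_n<R_n<\frac12T_n,\qquad\text{and hence}\qquad\log_2R_n\sim n^2.
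\]
Their proof identifies $2^{n+1}R_n/T_n$ with the average number of walls of a threshold chamber. Anthony \cite{Ant} showed that this average is at most $2n$. The number $R_n$ is also the sum of the Betti numbers $b_m$ of the arrangement. These have been studied for fixed $m$ \cite{Kuh,CS,ZB}, but the sum is dominated by $m=n-1$ and $m=n$.

\subsection{Threshold functions}

Zuev \cite{Zuev} proved that $\log_2T_n\sim n^2$, and Kahn, Koml\'os and Szemer\'edi \cite{KKS} found $T_n$ up to a factor $2^{O(n)}$. Irmatov \cite{Irm} announced that $T_n\sim2\binom{2^n-1}{n}$; see \cite{Xie} for the status of his argument. Xie \cite{Xie} proved this formula with relative error $O(n^{-A})$ for every fixed $A$, and showed that the average number of walls is $2n-O(n^{-A})$. Together these give
\begin{equation}\label{eq:xie}
R_n=\frac{2^{n^2-n+1}}{(n-1)!}\bigl(1+O(n^{-A})\bigr),
\end{equation}
which is the closest earlier result.

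\subsection{Spans of random vertices}

Odlyzko \cite{Odl} showed that extra vertices in the span of at most $n-10n/\log n$ random vertices come mainly from short linear relations. Short relations are likewise the main cause of singularity for a random square matrix \cite{KKS,Tik,HSW}. Arratia and DeSalvo \cite{AD} used them to give a lower bound expansion for the singularity probability. For random regular graphs, Lei \cite{Lei} proved that they account for the singularity probability to every polynomial order.

\subsection{Results and questions}

Terms of the form $P(n)\beta^n$ are not enough for a complete expansion (Remark~\ref{rem:inf}), so we use a larger class.

\begin{defn}[Elementary sequences]
A sequence is \textbf{elementary} if it has the form
\[
\frac{P(n)}{2^{kn}}\sum_{\substack{n_1+\dots+n_d=n-a\\ n_1,\dots,n_d\ge1}}\binom{n-a}{n_1,\dots,n_d}\int_{0<s_1<\dots<s_e<1}G(s)\,L(s,2^{-n_1},\dots,2^{-n_d})^{n-b}\,ds,
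\]
where $a,b,k$, $d\ge1$ and $e\ge0$ are fixed integers and $P,G,L$ are fixed polynomials with rational coefficients.
\end{defn}

Taking $d=1$, $e=0$ and $L$ constant recovers $P(n)\beta^n$ with $\beta$ rational.

\begin{thm}\label{thm:main}
For every $\eps>0$ there are finitely many elementary sequences $E_i$ such that
\[
R_n=\frac{2^{n^2-n+1}}{(n-1)!}\Bigl(\sum_iE_i(n)+O(\eps^n)\Bigr).
\]
The same statement holds for $T_n$, with prefactor $2^{n^2+1}/n!$. In particular, for each fixed $\eps$, both $R_n$ and $T_n$ can be computed with relative error $O(\eps^n)$ in time polynomial in $n$.
\end{thm}

The expansion begins as follows.

\begin{thm}\label{thm:first}
There are a polynomial $P$ and a constant $\beta<1/2$ such that
\[
R_n=\frac{2^{n^2-n+1}}{(n-1)!}\Bigl(\Phi+P(n)2^{-n}+O(\beta^n)\Bigr),
\]
where, with $m=n-1$,
\begin{align*}
\Phi=1&-\Bigl[\tfrac34\tbinom m3+\tbinom m2\Bigr]\bigl(\tfrac34\bigr)^n
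-\Bigl[\tfrac53\tbinom m5+2\tbinom m4\Bigr]\bigl(\tfrac58\bigr)^n\\
&+\Bigl[\tfrac{45}8\tbinom m6+\tfrac{45}2\tbinom m5+21\tbinom m4\Bigr]\bigl(\tfrac9{16}\bigr)^n
-\Bigl[\tfrac{35}8\tbinom m7+5\tbinom m6\Bigr]\bigl(\tfrac{35}{64}\bigr)^n\\
&+\frac m{2^n}\sum_{k\ge2}(-1)^k\Bigl[\tfrac12\tbinom{m-1}{k+1}+\tbinom{m-1}k\Bigr](1+2^{-k})^{n+1}.
\end{align*}
\end{thm}

Both theorems rest on the following estimate, which we prove in full.

\begin{thm}\label{thm:long}
Let $\eps>0$ and let $n$ be large. With probability at most $\eps^n$, a uniform $n\times n$ $0/1$ matrix has rank $n-1$ and both its left and right kernel vectors have at least $0.99n$ nonzero entries.
\end{thm}

The plan of its proof comes from Lei's work on regular graphs \cite{Lei}: singularity limits the entropy of certain boundary data, while eliminating indices makes that entropy grow. We carry out the two steps by different means, using a Hadamard matrix for the growth and integral cokernels for the limit. Cokernels were applied to question (3) by Xie \cite{Xie}, building on Nguyen and Wood \cite{NW}.

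Our implied constants are very large, so the theorems say nothing about the known exact values. The polynomial $P$ is given by a finite enumeration that we have not carried out.

\begin{prob}
Compute $P$ and the next exponential rate in Theorem~\ref{thm:first}.
\end{prob}

\subsection{Organization of the paper}

Section~\ref{sec:data} introduces our two data structures, \emph{weighted bases} and \emph{windows}. Section~\ref{sec:torus} studies kernel vectors modulo $1$, and Section~\ref{sec:long} proves Theorem~\ref{thm:long}. Section~\ref{sec:arr} returns to the arrangements and proves Theorems~\ref{thm:main} and~\ref{thm:first}. From the earlier sections it uses only Section~\ref{sec:weights} and the statement of Theorem~\ref{thm:long}.

\section{Data structures for flats and minors}\label{sec:data}

Logarithms are natural, $n$ is large, and constants may depend on $\eps$. Put $h=\frac12n\log n$. By Hadamard's inequality, the minors of an $n\times n$ $0/1$ matrix are at most $e^h$ in absolute value. A \emph{circuit} is a minimal dependent family of vectors. For an integer matrix $A$ with $q$ columns, $\cok A$ is the quotient of $\Z^q$ by the rows of $A$.

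\subsection{Weighted bases}\label{sec:weights}

Let $\Omega$ be either $\{0,1\}^n\setminus\{0\}$ or $\{x\in\{0,1\}^n:x_1=1\}$. The number $C(\Omega)$ of chambers of the arrangement with normals $\Omega$ is $R_n$ or $T_{n-1}$, respectively. A \emph{flat} is a subspace spanned by a subset of $\Omega$. Write $\mu(F)=\mu(0,F)$ for the M\"obius function of the lattice of flats. Zaslavsky's theorem (see \cite{Sta}) says that
\[
C(\Omega)=\sum_F|\mu(F)|,\qquad|\mu(F)|=(-1)^{\dim F}\mu(F).
\]

\begin{defn}[Weight]
Let $X$ be a matrix with rows $x_1,\dots,x_m$. If these are independent elements of $\Omega$, the \textbf{weight} of $X$ is
\[
\omega(X)=\int_{[0,1]^m}\prod_y\max\{s_i:x_i\text{ occurs in the expansion of }y\}\,ds,
\]
where $y$ runs over the other elements of $\Omega$ in the row span. Otherwise $\omega(X)=0$.
\end{defn}

\begin{lem}\label{lem:nbc}
For a flat $F$ of dimension $m$, the weights of the $m\times n$ matrices with row span $F$ add up to $m!\,|\mu(F)|$.
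\end{lem}

\begin{proof}
Order $\Omega$ linearly. By the broken circuit theorem \cite{Sta}, $|\mu(F)|$ counts the bases of $F$ in $\Omega$ for which no other $y\in F\cap\Omega$ is the largest element of its fundamental circuit. Now order $\Omega$ by independent uniform labels in $[0,1]$ and take expectations.
\end{proof}

Averaging over orders appears also in \cite{Irm}.

\subsection{Windows}

\begin{defn}[Window]
Let $M$ be an $n\times n$ $0/1$ matrix, with sets of rows $I\subseteq I'$ and sets of columns $J\subseteq J'$. The corresponding \textbf{window} $S$ is the indexed list of all minors $\det M[I'',J'']$ with $I\subseteq I''\subseteq I'$ and $J\subseteq J''\subseteq J'$. Its \textbf{size} is $\ell=|I'\setminus I|+|J'\setminus J|$. If $S\ne0$, its \textbf{height} is $\hgt S=|S|_\infty/\gcd S\le e^h$.
\end{defn}

Put $a=|J'|-|I|$. The \emph{bracket} of $a$ vectors in $\Z^{J'}$ is the determinant obtained by appending them as rows to $M[I,J']$. The \emph{listed vectors} are the rows $M[i,J']$ with $i\in I'\setminus I$ and the unit vectors $e_j$ with $j\in J'\setminus J$. Up to fixed signs, $S$ consists of the brackets of listed vectors. Let $\phi(x)$ be the list of brackets of $x$ with $a-1$ listed vectors. The map $\phi$ is linear, and $S$ determines it on listed vectors. Let $\Gamma=\phi(\Z^{J'})$, and let $\Gamma_0\subseteq\Gamma$ be generated by the images of the listed vectors.

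If $S\ne0$, the kernel of $\phi$ is the rational row span of $M[I,J']$. The bracket is then a determinant function on the $a$-dimensional space spanned by $\Gamma$. This space, this function and $\Gamma_0$ are all determined by $S$. Hence, when further vectors $x$ are listed, the new window is determined by $S$ and the values $\phi(x)$.

A \emph{step} enlarges $I'$ or $J'$, or shrinks $I$ or $J$, by one index. After transposing if necessary, it adds one listed vector.

We bound entropies by giving descriptions. The \emph{cost} of a description is its length, in nats, in a prefix code, so that Shannon entropy $H$ is at most the expected cost. A positive integer $k$ costs $2\log k+O(1)$.

\begin{lem}\label{lem:step}
Let $S'$ arise from $S\ne0$ by one step, and put $\kappa=\hgt S'/\hgt S$. Given $S$, we can describe $S'$ at cost $h+(\ell+3)\log\kappa+O(\ell+1)$.
\end{lem}

\begin{proof}
Let $x$ be the new listed vector. The covolume of the lattice generated by a family of vectors is the gcd of their brackets. So $g=\gcd S/\gcd S'\le\kappa$ is the index of $\Gamma_0$ in $\Gamma_0+\Z\phi(x)$, and $g\phi(x)\in\Gamma_0$.

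Choose a basis of listed vectors with bracket $\pm|S|_\infty$. It generates a sublattice of index $\hgt S$ in $\Gamma_0$. By Cramer's rule, the coordinates of $g\phi(x)$ in this basis are at most $\kappa$ in absolute value. After specifying $\lceil\kappa\rceil$, there remain at most $\lceil\kappa\rceil$ choices for $g$ and $(2\lceil\kappa\rceil+1)^a\hgt S$ choices for $g\phi(x)$. Finally $a\le\ell$.
\end{proof}

\section{Kernel vectors modulo one}\label{sec:torus}

This section adapts the least common denominator method of Rudelson and Vershynin \cite{RV}. Write $\|\theta\|$ for the Euclidean distance from $\theta$ to the nearest integer vector, and put $Q=\lceil\exp(n^{0.02})\rceil$. Let $A$ be a uniform $p\times q$ $0/1$ matrix with $n/100\le p,q\le n$. We use two regimes:
\[
\begin{array}{lllll}
\text{tall:}&p\ge q,&\sigma=n^{0.2},&\sigma_1=n^{0.2},&Q_*=Q;\\
\text{wide:}&0<q-p\le n^{0.991},&\sigma=n^{0.497},&\sigma_1=n^{0.002},&Q_*=n.
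\end{array}
\]

\begin{defn}[Returns]
A positive integer $k$ is a \textbf{return} of $\theta\in\R^q$ if $\|k\theta\|\le\min(\sqrt k,\sigma_1)$. We call $\theta$ \textbf{free} if it has no return $k\le Q_*$. We call it a \textbf{near-solution} if every entry of $A\theta$ is within $1/Q_*$ of an integer.
\end{defn}

Let $x$ be a uniform $0/1$ vector. The Fej\'er kernel and the bound $|\cos\pi y|\le e^{-\|y\|^2}$ give, for every real $c$ and integer $L\ge1$,
\begin{equation}\label{eq:fejer}
\Prob\bigl(\|x\cdot\theta-c\|\le1/L\bigr)\le\frac CL\sum_{0\le k<L}e^{-\|k\theta\|^2}.
\end{equation}
This is $O(1/L)$ if $L\le Q_*$ and $\theta$ has no return smaller than $L$.

\begin{lem}\label{lem:torus}
For every $\eps>0$ there is a $K$ with the following property. In either regime, with probability at least $1-\eps^n$, either some $K$ columns of $A$ are dependent or all of the following hold.
\begin{enumerate}
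\item[(i)] If $\theta\in\Q^q$, $A\theta\in\Z^p$ and $\|\theta\|\le\sigma$, then an integer multiple of $\theta$ is free, or $\theta$ has order at most $K'=(K+1)!$ modulo $\Z^q$.
\item[(ii)] If $|y|_\infty=1$ and $|Ay|_\infty\le1/(n^2Q_*)$, then $\alpha y$ is free for some $0<\alpha\le n^2$.
\item[(iii)] If $p-q\ge n^{0.99}/4$, then $|Ay|_\infty\ge|y|_\infty/(n^2Q)$ for all $y$, and $\cok A$ is finite of exponent at most $nQ$.
\end{enumerate}
\end{lem}

\begin{proof}
We first exclude near-solutions with $\|\theta\|\le\sigma$ whose first return $L$ lies in $(L_0,Q_*]$, where $L_0$ is a large constant. By the standard tail bound, we may assume that $A-\E A$ has operator norm at most $C\sqrt n$. The constants $C$ do not depend on $L_0$.

Translate $\theta$ so that $|\theta|_2\le\sigma$, and put $s=\min(\sqrt L,\sigma_1)$. Then $|L\theta-v|_2\le s$ for an integer vector $v$ with $|v|_2\le2L\sigma$. There are at most $(C+CL\sigma/\sqrt n)^q$ such $v$. For each possible pair $(L,v)$, fix in advance one $\theta_0$ with first return $L$ and $|L\theta_0-v|_2\le s$. Since $|\theta-\theta_0|_2\le2s/L$, we get $\|A\theta_0-c\mathbf1\|\le C\sqrt n\,s/L$ for one of the $L$ values $c\in\frac1L\Z/\Z$. By \eqref{eq:fejer}, each row $x$ satisfies
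\[
\E\exp\bigl(-L^2\|x\cdot\theta_0-c\|^2/s^2\bigr)\le Cs/L.
\]
Markov's inequality now bounds the total probability by
\[
\sum_{L_0<L\le Q_*}L\Bigl(C+\frac{CL\sigma}{\sqrt n}\Bigr)^q\Bigl(\frac{Cs}L\Bigr)^p\le C^n\Bigl(L_0^{-1/2}+\frac{\sigma\sigma_1}{\sqrt n}\Bigr)^{n/100},
\]
where we used $Q_*^{2+\max(q-p,0)}\le2^n$. This is $o(\eps^n)$ for large $L_0$. With $N=L_0!$, we may therefore assume:
\begin{equation}\label{eq:gap}
\text{if a near-solution $\theta$ is not free and $\|\theta\|\le\sigma$, then $\|N\theta\|\le N$.}
\end{equation}
Put $K=16N^4$ and suppose that any $K$ columns are independent.

(i) Suppose no multiple is free, and put $\theta_1=N\theta$, so that $\|\theta_1\|\le N$. Then $\|j\theta_1\|\le N^2$ for all $j\ge0$, by induction: write $j=Nj'+j''$ with $0\le j''<N$ and apply \eqref{eq:gap} to $j'\theta_1$. On average over $j$, each nonintegral coordinate of $\theta_1$ contributes at least $1/16$ to $\|j\theta_1\|^2$. So there are at most $K$ such coordinates. By Cramer's rule, a nonzero minor of order at most $K$ annihilates $\theta_1$ modulo $\Z^q$. Thus $\theta$ has order at most $N\cdot K!\le K'$.

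(ii) Each $\alpha y$ with $0<\alpha\le n^2$ is a near-solution. Suppose none is free. Starting from small $\alpha$ and iterating \eqref{eq:gap}, we get $\|\alpha y\|\le N$ throughout this range. On average over $\alpha$, each coordinate with $|y_j|\ge n^{-2}$ contributes at least $1/24$ to $\|\alpha y\|^2$. So there are at most $K$ such coordinates. The restriction $y'$ of $y$ to them has $|y'|_\infty=1$ and $|Ay'|_\infty\le2/n$. This contradicts Cramer's rule.

(iii) Cut the torus into $(nQ)^q$ cubes of side $1/(nQ)$. Fix a free point in each cube that has one, and apply \eqref{eq:fejer} to it. A free near-solution exists with probability at most $(nQ)^q(C/Q)^p=o(\eps^n)$. If there is none, (ii) gives the first assertion. Moreover, every $\theta$ with $A\theta\in\Z^p$ then has a return $k\le Q$, and (i) applied to $k\theta$ shows that $\theta$ has order at most $K'Q$. These $\theta$ form the character group of $\cok A$.
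\end{proof}

\section{Long relations}\label{sec:long}

In this section we prove Theorem~\ref{thm:long} by contradiction. Suppose that its event has probability greater than $\eps^n$ for infinitely many $n$.

\subsection{The conditioned matrix}

Take $K$ from Lemma~\ref{lem:torus} with $\eps/8$ in place of $\eps$. Call a set of $K$ rows \emph{fragile} if it becomes dependent after deleting at most $\sqrt n$ columns, and likewise for columns. A given set is fragile with probability at most $2^{-n/2}$, independently for disjoint sets of rows. So with probability $1-o(\eps^n)$, boundedly many rows and columns meet all fragile sets. Add to them one index from the support of each kernel vector. At a polynomial loss in probability, we may assume that all these indices exceed $n'$, where $n-n'$ is a constant.

Let $\mathcal E$ be the set of all matrices with the following properties.
\begin{enumerate}
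\item[(E1)] The event of Theorem~\ref{thm:long} holds, and each kernel vector has a nonzero entry with index greater than $n'$.
\item[(E2)] No fragile set of rows or columns lies in $[n']$.
\item[(E3)] The matrix and its transpose satisfy (i) and (ii) in the tall regime.
\item[(E4)] Every square submatrix has corank at most $n^{0.6}$ modulo every prime up to $Q^2$.
\end{enumerate}
Over any field, a uniform $0/1$ vector lies in a given subspace of codimension $d$ with probability at most $2^{-d}$. So (E4) fails with probability at most $8^nQ^22^{-n^{1.2}}$. Hence $\mathcal E$ has probability at least $e^{-\Delta}$, where $\Delta=n\log(2/\eps)=O(n)$.

From now on $M$ is uniform on $\mathcal E$. Its law is invariant under permutations of the first $n'$ rows and of the first $n'$ columns. The \emph{deficiency} of $k$ entries, given some others, is $k\log2$ minus their conditional entropy. The whole matrix has deficiency at most $\Delta$.

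Consider a fixed submatrix of $M[[n'],[n']]$, or its transpose, in one of the two regimes. By (E2) and symmetry, it has $K$ dependent columns with probability $O(n^K0.99^{\sqrt n})$. Therefore it satisfies (i)--(iii) with probability at least $1-\exp(-n^{0.4})$.

Let $S_{b,c}$ be the window with $I=[n'-b]$, $J=[n'-c]$ and $I'=J'=[n]$. It is nonzero by (E1). The quantity $\E\log\hgt S_{b,b}$ is nondecreasing in $b$ and lies in $[0,h]$. So there is a power $w$ of $100$, with $n^{0.99}\le w\le n^{0.99}\log n$, such that
\begin{equation}\label{eq:scale}
\E\log\hgt S_{w,w}-\E\log\hgt S_{w/100,w/100}=o(h).
\end{equation}
The next two propositions give the desired contradiction.

\begin{prop}\label{prop:lower}
$H(S_{w,w})\ge1.6\,wh$.
\end{prop}

\begin{prop}\label{prop:upper}
$H(S_{w,w})\le(1.56+o(1))\,wh$.
\end{prop}

\subsection{Growth of entropy}

\begin{proof}[Proof of Proposition~\ref{prop:lower}]
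Put $r=0.96w$ and $r_1=0.01w$, and let $t$ be the largest power of $2$ not exceeding $n^{0.9}$. For $z=(p,p',q,q')$, let $F(z)$ be the entropy of the window $S$ with $I=[p]$, $I'=[p']$, $J=[q]$ and $J'=[q']$. Write $\partial$ for forward differences. All windows below satisfy
\[
n/100\le p\le p'\le n'-r_1,\quad n/100\le q\le q'\le n'-r_1,\quad r/2\le p'-q,\,q'-p\le2r.
\]

We may assume that $M[I',J]$, $M[I,J']$ and their transposes satisfy (i)--(iii). Indeed, our variables take $e^{O(n^2)}$ values, so the complementary event changes each entropy estimate by $O(1)$. By (iii), $S\ne0$.

Let $x\in\{0,1\}^{J'}$. By (iii) for $M[I',J]$ and duality, $x$ is a real combination of listed vectors and rows of $M[I,J']$ whose coefficients have total absolute value at most $n^5Q$. Also $\Gamma/\Gamma_0$ is a quotient of $\cok M[I',J]$, so it has exponent at most $nQ$. Hence listing $x$ multiplies the height by at most $Q^3$. By Lemma~\ref{lem:step},
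\begin{equation}\label{eq:crude}
\phi(x)\text{ can be described from $S$ at cost }O(rn^{0.02}).
\end{equation}
The same holds after transposing, so all first differences of $F$ are $O(rn^{0.02})$. By (E4), $\Gamma/\Gamma_0$ has at most $n^{0.6}$ generators, so
\begin{equation}\label{eq:gamma}
H(\Gamma\mid S)=O(n^{0.6}r\log Q)=O(rt).
\end{equation}

\emph{Two modifications of the next rows.} Let $I_0$ be the $t$ rows following $I'$, and let $J_0$ be the last $t$ columns of $J$. Let $\Had$ be a Hadamard matrix indexed by $I_0\times J_0$, so that its entries are $\pm1$ and $\Had^{\mathsf T}\Had=t\,\mathrm{Id}$. Let $\zeta$ be a diagonal matrix of uniform signs, independent of $M$. For $i\in I_0$, put $x_i=M[i,J']$, and obtain $x_i^\pm$ from it by replacing the entry in each column $j\in J_0$ with $(1\pm\Had_{ij}\zeta_j)/2$. With $O^\pm=(\phi(x_i^\pm))_{i\in I_0}$ and $X=(\phi(e_j))_{j\in J_0}$, we have
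\[
O^+-O^-=\Had\zeta X.
\]
Thus $\Had^{\mathsf T}O^+$ and $\Had^{\mathsf T}O^-$ have the same class $Y$ in $(\Gamma/t\Gamma)^t$. Writing $\mathcal F=(S,\Gamma,\zeta)$, submodularity of entropy gives
\begin{equation}\label{eq:submod}
H(O^+\mid\mathcal F)+H(O^-\mid\mathcal F)\ge H(O^+,O^-\mid\mathcal F)+H(Y\mid\mathcal F).
\end{equation}
We estimate these terms in turn.

\emph{The left side.} The region $(p',n']\times(q'-t,n']$ contains at least $r_1^2/t$ disjoint $1\times t$ strips. Reveal them after all other entries. By symmetry, each then has deficiency at least that of $x_i|_{J_0}$ given $M[I',J']$ and the rest of $x_i$. The latter deficiency is therefore at most $\Delta t/r_1^2=O(n^{-0.08})$.

For a single $i$, the new entries of $x_i^\pm$ are uniform and independent of $M$. By Pinsker's inequality, given $M[I',J']$ we can couple $x_i^\pm$ with $x_i$ so that they differ with overall probability $O(n^{-0.04})$. By \eqref{eq:crude}, $H(\phi(x_i^\pm)\mid S)\le H(\phi(x_i)\mid S)+O(r)$. Summing over $i$,
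\[
H(O^\pm\mid\mathcal F)\le t\,\partial_{p'}F(z)+O(rt).
\]

\emph{The joint entropy.} From $O^\pm$ and $\zeta$ we recover $X$. With the $t^2$ entries of $M[I_0,J_0]$ we then recover all $\phi(x_i)$. Together with $S$, these determine the window at $(p,p'+t,q-t,q')$. So by \eqref{eq:gamma},
\[
H(O^+,O^-\mid\mathcal F)\ge F(p,p'+t,q-t,q')-F(z)-O(rt).
\]

\emph{The common part.} Condition on $M[I',J']$ and $\zeta$. Let $W$ be the integer kernel of $M[I,J']$, which has rank $a=q'-p$. The characters of $\Gamma/t\Gamma$ are $\phi(x)\mapsto\exp(2\pi\sqrt{-1}\,x\cdot v/t)$ with $v\in W/tW$. No multiple of $v/t$ is free in the wide regime, because $t$ is a return. By (i), $\|v/t\|>\sigma$ for all but at most $(K')^a$ classes $v$.

Suppose for the moment that the rows $x_i$ are independent and uniform. Apart from those classes, the Fourier coefficients of $\phi(x_i^+)$ modulo $t\Gamma$ are at most $e^{t-\sigma^2}\le t^{-a}$. So each value has probability at most $2(K'/t)^a$. The kernel of $\Had^{\mathsf T}$ on $(\Z/t)^t$ is $\Had\Z^t/t\Z^t$, which has order $t^{t/2}$. So each value of $Y$ has probability at most $t^{-at/2}e^{O(at)}$. Passing to the true law of the rows lowers the resulting entropy bound by at most their deficiency, which is at most $\Delta$. Hence
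\[
H(Y\mid\mathcal F)\ge\tfrac12at\log t-O(rt).
\]

\emph{Averaging.} Substituting in \eqref{eq:submod}, we obtain
\begin{equation}\label{eq:row}
2t\,\partial_{p'}F(z)\ge F(p,p'+t,q-t,q')-F(z)+\tfrac12(q'-p)t\log t-O(rt).
\end{equation}
Let $\bar F(z)$ be the average of $F(z+y)$ over $y\in\{0,\dots,r_1-1\}^4$. Since the first differences of $F$ are $O(rn^{0.02})$, the second differences of $\bar F$ are $O(n^{0.02})$. Consequently
\[
\bar F(p,p'+t,q-t,q')-\bar F(z)=t(\partial_{p'}-\partial_q)\bar F(z)+O(rt).
\]
Averaging \eqref{eq:row} at $z_k=(k,k+r,k,k+r)$ now gives
\[
(\partial_{p'}+\partial_q)\bar F(z_k)\ge\tfrac12r\log t-O(r).
\]
By transposition, the same bound holds for $(\partial_{q'}+\partial_p)\bar F(z_k)$. Adding the two,
\[
\bar F(z_{k+1})-\bar F(z_k)\ge r\log t-O(r).
\]
Sum this over $n/50\le k<n'-w$, a range with at least $0.97n$ terms. We find $\bar F(z_{n'-w})\ge1.67\,wh$. Every window in this last average is a sublist of $S_{w,w}$.
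\end{proof}

\subsection{Singularity limits the entropy}

For a finite abelian group $G$, let $G[\lambda]$ be the subgroup killed by $\lambda$. Since $|G[\lambda]|=|G/\lambda G|$, this number does not increase on passing to subgroups or quotients.

\begin{proof}[Proof of Proposition~\ref{prop:upper}]
Put $A=(n'-b,n]$ and $B=(n'-c,n]$. We bound the joint entropy of $S_{b,c}$ and $M[A,B]$ as $b$ and $c$ increase from $w/100$ to $w$.

The initial window has size $\ell=w/50+O(1)$. Describe one of its nonzero minors and apply Lemma~\ref{lem:step} $\ell$ times. The logarithms of the height ratios add up to at most $h$. So the initial entropy is at most $(2\ell+4)h+O(\ell^2)=(0.04+o(1))wh$.

Now consider the step from $c$ to $c+1$. Put $j=n'-c$ and $B'=B\cup\{j\}$, and let $\kappa$ be the height ratio of the step. At cost $O(w)$ we learn $Z=M[A,B']$. It remains to describe $\phi(e_j)$.

Let $M^*$ be a copy of $M$ that agrees with $M$ outside $A\times B'$ and is conditionally independent of $M$ given those entries. Put $Z^*=M^*[A,B']$. The mutual information of $Z^*$ and $M$ is at most the deficiency of $Z^*$ given the outside entries, hence at most $\Delta$. So we may treat $Z^*$ as known, at an entropy cost $O(n)$.

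Let $u$ and $v$ be primitive integer left and right kernel vectors of $M^*$. Its adjugate is $\pm\tau vu^{\mathsf T}$ for a positive integer $\tau$, and
\begin{equation}\label{eq:adj}
\tau\,|u|_\infty|v|_\infty\le e^h.
\end{equation}
Let $D$ be the cokernel of $M^*$ with column $j$ deleted. If $v_j\ne0$, then $|D|=\tau|v_j|$. Put
\[
\lambda=\sum_{i\in A}u_i(M_{ij}-M^*_{ij}),\qquad\eta=\exp\Bigl(-\frac nw\sqrt{\log n}\Bigr).
\]

\begin{lem}\label{lem:generic}
With probability at least $0.99-o(1)$ we have $v_j\ne0$,
\begin{equation}\label{eq:generic}
|\lambda|\ge\eta|u|_\infty\qquad\text{and}\qquad\log|D[\lambda]|\le\tfrac12\log|D|+n.
\end{equation}
\end{lem}

We postpone the proof to the next subsection. When the event of the lemma fails, we use Lemma~\ref{lem:step}. Suppose that it holds.

Let $M'$ be $M^*$ with column $j$ replaced by that of $M$. Then
\[
u^{\mathsf T}M'=\lambda e_j^{\mathsf T},\qquad\det M'=\pm\tau v_j\lambda\ne0.
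\]
The matrix $M'$ differs from $M$ only in $A\times B$. So the images $\psi_i$ under $\phi$ of its rows $i\in A$ are known elements of $\Gamma_0$. They form a basis of a sublattice $\Psi$ of finite index, and
\[
\lambda\phi(e_j)=\sum_{i\in A}u_i\psi_i.
\]
The known group $G=\Gamma_0/\Psi$ is a subquotient of $\cok M'$. In $\cok M'$ the element $e_j$ is killed by $\lambda$, and the quotient by it is $D$. Therefore $|G[\lambda]|\le|\lambda|\,|D[\lambda]|$.

To describe $\phi(e_j)$, first give the integer $g\le\kappa$ from the proof of Lemma~\ref{lem:step}, so that $g\phi(e_j)\in\Gamma_0$. Next give $\gcd(\lambda,|G|)$, which determines $G[\lambda]$. This costs $O(n)$, because an integer up to $e^h$ has $e^{O(h/\log h)}$ divisors. Then give the class of $g\phi(e_j)$ in $G[\lambda]$. Its coordinates in the basis $(\psi_i)$ are at most $g/\eta$ in absolute value, so at most $(3g/\eta)^{|A|}$ choices remain.

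Now $|\lambda|\le n|u|_\infty$ and $|A|\log(1/\eta)=o(h)$. Including the case where the event fails, the step increases the entropy by at most
\[
\E\bigl[\log|u|_\infty+\tfrac12\log(\tau|v|_\infty)\bigr]+(0.01+o(1))h+O(w)\,\E\log\kappa.
\]
A step in $b$ satisfies the same bound with $u$ and $v$ exchanged. In every step $M^*$ has the law of $M$. By \eqref{eq:adj}, the leading terms for one step of each kind add up to at most $1.5h$. There are fewer than $w$ such pairs, and by \eqref{eq:scale} the terms $\E\log\kappa$ add up to $o(h)$. The total is at most $(0.04+1.5+0.02+o(1))wh$.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:generic}}

By (E1) and symmetry, $v_j\ne0$ with probability at least $0.99-o(1)$. Given such an $M^*$, call $z\in\{0,1\}^A$ \emph{bad} if $\lambda(z)=\sum_{i\in A}u_i(z_i-M^*_{ij})$ violates \eqref{eq:generic}. We first show that the expected proportion of bad vectors is at most $n^4\eta$. By symmetry we may fix $M^*$, take $A\cap[n']$ to be a uniform $b$-subset, and take $z$ uniform.

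Let $\theta\in\R^n$ be free in the tall regime. For $\sigma^2\le k\le Q$ we have $\|k\theta\|>\sigma$, and Maclaurin's inequality gives
\[
\E_A\exp\Bigl(-\sum_{i\in A}\|k\theta_i\|^2\Bigr)\le\exp\Bigl(-\frac{b\sigma^2}{4n}\Bigr)\le\frac1Q.
\]
So by \eqref{eq:fejer}, for integers $L\le Q$,
\begin{equation}\label{eq:sub}
\Prob_{A,z}\Bigl(\Bigl\|\sum_{i\in A}\theta_i(z_i-M^*_{ij})\Bigr\|\le\frac1L\Bigr)\le\frac nL.
\end{equation}
By (E3), some $\alpha u/|u|_\infty$ with $\alpha\le n^2$ is free. So the first inequality in \eqref{eq:generic} fails with probability at most $2n^3\eta$.

Let $k\ge Q^2$ be an integer. If $u/k$ is not free, it has a return $L\le Q$. Then $Lu/k$ has order at least $Q$, so it has a free multiple by (i). In both cases \eqref{eq:sub} shows that $k$ divides $\lambda(z)$ with probability at most $n/Q$.

For each prime $\pi$ dividing $|D|$, let $\pi^e$ be its largest power below $Q^2$, allowing $e=0$. Give $\pi$ the mass $\log|D[\pi^e]|$. The total mass is at most $\log|D|$, and by (E4) each mass is at most $2n^{0.6}\log Q$. Put $s=\lceil4\log Q/\log\log Q\rceil$, so that $s!\ge Q^2$ and $4^s=Q^{o(1)}$. Sort the primes by decreasing mass and cut them into consecutive blocks of $2s$, the last possibly shorter. Take as \emph{test moduli} all the powers $\pi^{e+1}$ and all products of $s$ distinct primes from one block. There are $Q^{o(1)}$ of them, each at least $Q^2$. So with probability at least $1-Q^{-1/2}$, none divides $\lambda(z)$.

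In that case $\log|D[\lambda(z)]|$ is at most the mass of the primes dividing $\lambda(z)$, and each block has fewer than $s$ of those. In the first block their mass is at most $n$. In any later block it is at most half the mass of the preceding block. This gives the second inequality in \eqref{eq:generic}, and proves the bound $n^4\eta$.

By Markov's inequality, the proportion of bad vectors is at most $\sqrt\eta$ with probability $1-o(1)$. The block $Z$ has deficiency at most $\Delta$ given $M^*$. By symmetry among $c+1$ of its columns, $M[A,j]$ has deficiency $O(n/w)$ given $M^*$. A law with deficiency $d$ gives mass at most $(d+\log2)/\log(1/\delta)$ to a set of proportion $\delta$. So $M[A,j]$ is bad with probability $o(1)+O(1/\sqrt{\log n})$. This proves the lemma, and with it Theorem~\ref{thm:long}. \qed

\section{The resonance and threshold arrangements}\label{sec:arr}

\subsection{Reduction to short relations}

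\begin{cor}\label{cor:rect}
Let $\eps>0$, let $K$ be a sufficiently large constant, and let $0.999n\le m\le n$. With probability at most $\eps^n$, a uniform $m\times n$ $0/1$ matrix has both a row circuit and a column circuit with more than $K$ elements.
\end{cor}

\begin{proof}
Circuits of size $K<k\le0.995n$ are handled as in \cite{Odl}. The relation among $k$ rows is determined by $k-1$ of the columns. By the Erd\H os--Littlewood--Offord inequality, each other column satisfies it with probability at most $k^{-1/2}$. Counting row and column circuits, the total probability is at most $2\cdot4^nK^{-0.002n}$.

Suppose both circuits have more than $0.995n$ elements. Remove one element from each, extend what remains to a row basis and a column basis, and put the two elements back. The result is a square submatrix of corank one whose kernel vectors have the two circuits as supports. Apply Theorem~\ref{thm:long} to each of the at most $4^n$ such submatrices.
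\end{proof}

Fix $\eps$, and call a quantity \emph{negligible} if it is at most $n^{O(1)}\eps^n$. Choose $j_0$ with $2^{-j_0}\le\eps$, and choose $K\ge7$ as in Corollary~\ref{cor:rect} for $\eps/2$. An integer vector is \emph{short} if it has at most $K$ nonzero entries, each at most $K!$ in absolute value. Let $X$ be a uniform $m\times n$ $0/1$ matrix, where $m=n-j$ and $1\le j\le j_0$. Let $V(X)$ be the span of the short vectors in $\ker X$.

For an independent set $U\subseteq[m]$ of rows, let $\nu_U$ count the elements of $\Omega$, other than these rows, that are combinations of them with all coefficients nonzero. Call $U$ \emph{active} if $|U|\le K$ and $U$ is either a circuit or an independent set with $\nu_U>0$.

\begin{lem}\label{lem:short}
There is a constant $K_1$ such that the following hold outside an event of negligible probability.
\begin{enumerate}
\item[(a)] $\dim V(X)\le j_0$.
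\item[(b)] If $V(X)\ne\ker X$, then every row circuit has at most $K$ elements, and every $0/1$ vector in the row span is a combination of at most $K$ rows.
\item[(c)] Some set $C$ of at most $K_1$ rows has $|U\setminus C|\le1$ for every active $U$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) A given $j_0$-tuple of independent short vectors lies in $\ker X$ with probability at most $2^{-j_0m}$.

(b) Append to $X$ a $0/1$ vector from its row span. The kernel is unchanged and is not spanned by short vectors, so some column circuit has more than $K$ elements. Apply Corollary~\ref{cor:rect}, losing a factor $2^n$ for the appended row.

(c) Otherwise we can greedily choose active sets $U_1,\dots,U_k$, with $k=\lfloor K_1/K\rfloor$, each having two indices outside the earlier ones. Each is the support of a linear form, with coefficients from a fixed finite set, that takes values in $\{0,1\}$ on every column. Given the earlier coordinates of a column, this has probability at most $3/4$. The total probability is at most $n^{O(1)}(3/4)^{kn}$.
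\end{proof}

Put $\chi_U=0$ for an active circuit, $\chi_U=(\max_{i\in U}s_i)^{\nu_U}$ for any other active set, and $\chi_U=1$ otherwise. Define
\[
\omega'(X)=\int_{[0,1]^m}\prod_U\chi_U\,ds.
\]
In the threshold case, we multiply $\omega'$ and its variants below by the indicator that the first column of $X$ consists of ones. Let $f_j(V)$ be $1$ if $j-\dim V$ is odd and positive, and $0$ otherwise.

\begin{prop}\label{prop:reduce}
Up to a negligible multiple of $2^{n^2-n}/(n-1)!$,
\[
C(\Omega)=2\sum_{j=1}^{j_0}\frac{2^{n(n-j)}}{(n-j)!}\,\E\bigl[\omega'(X)f_j(V(X))\bigr].
\]
\end{prop}

\begin{proof}
Let $\V$ be the family of spans of at most $j_0$ short vectors. It has $n^{O(1)}$ members, in boundedly many orbits under coordinate permutations. By M\"obius inversion there is a bounded function $\gamma$ on $\V$ with $\sum_{V\subseteq V_0}\gamma(V)=(-1)^{n-\dim V_0}$ for all $V_0\in\V$. Each sum $\sum_{F\subseteq V^\perp}\mu(F)$ is $0$ or $1$. Hence
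\[
C(\Omega)=\sum_F\mu(F)\Bigl((-1)^{\dim F}-\sum_{V\subseteq F^\perp}\gamma(V)\Bigr)+O(n^{O(1)}).
\]
By Lemma~\ref{lem:nbc}, the flats of codimension greater than $j_0$ contribute at most $n^{O(1)}\sum_{m<n-j_0}2^{nm}/m!$, which is within the allowed error.

A flat of codimension $j\le j_0$, with basis $X$, contributes $2|\mu(F)|f_j(V(X))$. So Lemma~\ref{lem:nbc} gives the formula with $\omega$ in place of $\omega'$. If $f_j(V(X))=1$ then $V(X)\ne\ker X$, and Lemma~\ref{lem:short}(b) gives $\omega(X)=\omega'(X)$ outside a negligible event.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

The number of active sets need not be bounded, because many of them can share a common part. Call $U_0\subseteq[m]$ a \emph{stem} if $U_0\cup\{i\}$ is active for more than $K_1$ indices $i\notin U_0$. Say that $J\subseteq[m]$ \emph{sees} an active set $U$ if $U\subseteq J$, or if $U=U_0\cup\{i\}$ for a stem $U_0\subseteq J$ and an index $i\notin U_0$. Let $\omega_J$ be the integral of the product of the $\chi_U$ seen by $J$. Thus $\omega_{[m]}=\omega'$.

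Suppose that Lemma~\ref{lem:short}(c) holds. Every stem has an active extension by an index outside $C$, so every stem lies in $C$. Let $J^*$ be the union of $C$ and all active sets that are not a stem plus one index. Then $|J^*|\le K_2=K_1+K_12^{K_1}$, and $\omega_J$ depends only on $J\cap J^*$. By M\"obius inversion,
\[
\omega'=\sum_{|I|\le K_2}\ \sum_{J\subseteq I}(-1)^{|I\setminus J|}\omega_J.
\]
Likewise, when (a) holds, $f_j(V(X))=\sum_{V\in\V}\gamma_j(V)\mathbf1_{XV=0}$, where $\gamma_j(V)$ depends only on the orbit of $V$ and not on $n$. Both right sides are polynomially bounded for every $X$. So we may substitute them in Proposition~\ref{prop:reduce} with negligible error.

There are boundedly many types of pairs $(J,V)$ under permutations of the rows and of the columns other than the first. The number of pairs of each type is a polynomial in $n$. It therefore suffices to show that $\E[\omega_J\mathbf1_{XV=0}]$ is a finite sum of elementary sequences.

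Let $\iota(U_0)$ indicate that $U_0$ is not a stem. The integrand of $\omega_J$ is
\[
\prod_{U\subseteq J}\chi_U\prod_{U_0\subseteq J}\Bigl(\iota(U_0)+(1-\iota(U_0))\prod_{i\notin J}\chi_{U_0\cup\{i\}}\Bigr).
\]
Write $\iota(U_0)$ as a sum over the possible sets of at most $K_1$ indices that extend $U_0$ to an active set. Multiply out, and in each term add these indices to $J$. Up to relabeling we get boundedly many terms, with polynomial multiplicities, of the form
\[
\pm\,g(X_{J'},s_{J'})\prod_{i\notin J'}f(X_{J'},x_i,s_{J'},s_i),
\]
where $|J'|$ is bounded. Once the order of the labels $s$ is fixed, each factor is $0$ or a monomial in the labels. It is determined by the set of distinct columns of the submatrix involved.

Call a column \emph{special} if it is the first column or lies in the support of $V$, and let $a$ be the number of special columns. Fix the order of $s_{J'}$, the special columns of $X_{J'}$, and the set of $d$ patterns that occur among its other columns. There are boundedly many such choices. If the multiplicities of the patterns are also fixed, as $n_1,\dots,n_d$, then these data for $X_{J'}$ have probability
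\[
2^{-|J'|n}\binom{n-a}{n_1,\dots,n_d}.
\]
On the columns with the $l$th pattern, a further row $x_i$ is all $0$, all $1$, or mixed with probabilities $2^{-n_l}$, $2^{-n_l}$ and $1-2^{1-n_l}$. So the mean of $f\cdot\mathbf1_{x_i\perp V}$ over $x_i$ and $s_i$ is a rational polynomial $L(s_{J'},2^{-n_1},\dots,2^{-n_d})$. The rows outside $J'$ are independent, so together they contribute $L^{n-j-|J'|}$. This is the required form.

Finally, $\eps$ is arbitrary, and elementary sequences are closed under shifting $n$ and under multiplication by $2^{\pm n}$ and by polynomials. This gives both expansions.

An elementary sequence is a sum of $O(n^d)$ integrals. Each integrand is a polynomial of degree $O(n)$ in boundedly many variables, with coefficients of polynomial bit length. So it can be evaluated exactly in polynomial time. The error is a relative one because $R_n$ and $T_n$ are asymptotic to their prefactors, by \eqref{eq:xie} and \cite{Xie}. \qed

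\subsection{The most likely relations}

Now take $\Omega=\{0,1\}^n\setminus\{0\}$ and $m=n-1$, and put $x_0=0$ and $s_0=0$. A \emph{form} is a vector $c=(c_0,\dots,c_m)$ with sum $1$ that is not a unit vector. We require that at most $K$ of $c_1,\dots,c_m$ are nonzero, each a ratio of integers of absolute value at most $K!$. The form \emph{holds} if $\sum c_ix_i\in\{0,1\}^n$. A family $\U$ of forms holds with probability $\rho(\U)^n$, where
\[
\rho(\U)=\Prob\bigl(|c\cdot\xi|=1\text{ for all }c\in\U\bigr)
\]
and $\xi$ is uniform in $\{\pm1\}^{m+1}$. A \emph{$k$-form} has exactly $k$ nonzero entries, all $\pm1$.

The values of $\rho$ above $1/2$ were determined by Groenland and Johnston \cite{GJ}. We need the families themselves, so we include a proof.

\begin{lem}\label{lem:class}
The nonempty families with $\rho>1/2$ are the following.
\begin{enumerate}
\item A single $3$-, $5$- or $7$-form, with $\rho=3/4$, $5/8$ or $35/64$.
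\item Two $3$-forms sharing at most one index, or a $5$-form together with a $3$-form that is a restriction of it up to sign. Here $\rho=9/16$.
\item A \emph{star}: $k\ge2$ $3$-forms with distinct supports that contain a common pair of indices, the \emph{center}, and agree on it up to sign. Here $\rho=\frac12+2^{-k-1}$.
\end{enumerate}
Every other nonempty family contains at most three forms that together have $\rho\le1/2$.
\end{lem}

\begin{proof}
If $\rho(\{c\})>1/2$, then in each direction some edge of the cube has $|c\cdot\xi|=1$ at both ends. So $c$ is a $k$-form, with $k$ odd. Then $\rho=2^{-k}\binom{k+1}{(k+1)/2}$, which exceeds $1/2$ only for $k\le7$.

Consider two such forms. Suppose that on two common indices $i,j$ they do not agree up to sign. Given the other signs, one form fails for some choice with $\xi_i=\xi_j$, and the other fails for some choice with $\xi_i\ne\xi_j$. So $\rho\le1/2$.

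Otherwise, after sign changes, the forms are sums of $a$ common signs and of $b\ge d$ private signs, respectively. Let $[k]_i$ be the $i$th largest of the numbers $\binom k0,\dots,\binom kk$, or $0$ if $i>k+1$. If $(a,b,d)\ge(a_0,b_0,d_0)$ coordinatewise, then conditioning on the surplus signs and using the rearrangement inequality gives
\[
\rho\le2^{-a_0-b_0-d_0}\sum_i[a_0]_i\,[b_0+1]_i\,[d_0+1]_i.
\]
This is at most $1/2$ for $(0,4,2)$, $(2,3,1)$, $(3,2,2)$, $(3,4,0)$, $(4,1,1)$ and $(5,2,0)$. When $a+b\ge5$, only $(a,b,d)=(3,2,0)$ remains. This settles pairs.

Now consider triples all of whose pairs are on the list. A $5$-form with two of its restrictions has $\rho=1/2$, whether these share one index or two. Three $3$-forms that pairwise share two indices, and are not a star, are equivalent to $\xi_1+\xi_2+\xi_3$, $\xi_1+\xi_2+\xi_4$ and $\xi_1+\xi_3+\xi_4$. Again $\rho=1/2$.

In the remaining case, condition on two $3$-forms that share at most one index. Two signs then have correlation $\pm1/3$ if they lie in a common support, and at most $1/9$ in absolute value otherwise. The third form holds with conditional probability $(3-\Sigma)/4$, where $\Sigma$ is the sum of the three correlations between its terms. If at most one of these is $\pm1/3$, then $\Sigma\ge-5/9$. Otherwise the third form uses the shared index and one more index from each support. One correlation is then the product of the other two, and again $\Sigma\ge-5/9$. So $\rho\le\frac9{16}\cdot\frac89=\frac12$.

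Finally, a family all of whose triples are stars is a star.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:first}}

Below, $\beta$ denotes a constant smaller than $1/2$ that may increase from line to line. Apply Proposition~\ref{prop:reduce} with $\eps=1/4$. Relative to the prefactor, the terms with $j\ge2$ are $O(\beta^n)$; for $j=2$ this is because $V(X)\ne0$ is required.

For $j=1$ we need $V(X)=0$. Up to probability $O(\beta^n)$, this fails only through a single zero column or a single pair of equal columns, with no active set present. Hence
\[
R_n=\frac{2^{n^2-n+1}}{(n-1)!}\Bigl(\E\omega'-\tbinom{n+1}2\,2^{-m}+O(\beta^n)\Bigr).
\]

Put $s_c=\max_{i\in\supp c}s_i$. If no circuit is active, then $\omega'=\int\prod s_c\,ds$, with the product over the forms that hold. Expanding this product suggests the approximation
\[
\tilde\omega=\sum_{\U\text{ holds},\ \rho(\U)>1/2}\ \int\prod_{c\in\U}(s_c-1)\,ds.
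\]
It is polynomially bounded. To see this, fix a center $\{a,b\}$ and a restriction to it up to sign. Together with the empty family and the single forms, the corresponding stars add up to
\begin{equation}\label{eq:star}
\int\prod_{i\ne a,b}\bigl(1-k_i(1-\max(s_a,s_b,s_i))\bigr)\,ds,
\end{equation}
where $k_i\le2$ counts the relevant forms on $\{a,b,i\}$ that hold. Each factor lies in $[-1,1]$.

\emph{The mean of $\tilde\omega$ is $\Phi$.} Suppose that $c$, $c'$ and their union involve $a$, $b$ and $u$ indices other than $0$. Then
\[
\int(1-s_c)\,ds=\frac1{a+1},\qquad\int(1-s_c)(1-s_{c'})\,ds=\frac1{u+2}\Bigl(\frac1{a+1}+\frac1{b+1}\Bigr).
\]
A set of $3$, $5$ or $7$ indices supports $3$, $10$ or $35$ forms of type (1). This gives the three subtracted terms of $\Phi$. For pairs of type (2) on a given index set, the table lists their number times their integral.
\[
\renewcommand{\arraystretch}{1.3}
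\begin{array}{l|c|c|c}
&\text{indices}&0\text{ not used}&0\text{ used}\\\hline
\text{disjoint $3$-forms}&6&90\cdot\frac1{16}&90\cdot\frac1{12}\\
\text{one shared index}&5&135\cdot\frac1{14}&27\cdot\frac19+108\cdot\frac7{72}\\
\text{$5$-form and restriction}&5&90\cdot\frac5{84}&54\cdot\frac4{45}+36\cdot\frac3{40}
\end{array}
\]
Summing over index sets gives $\frac{45}8\binom m6+\frac{45}2\binom m5+21\binom m4$.

A center and $k$ further indices carry $2^k+1$ stars. Let $y$ be the larger label in the center, and put $\varphi=(1-y^2)/2$. The index $0$ is either unused, used outside the center, or in the center. Accordingly, the integrals of $\prod(1-s_c)$ over all choices of indices add up to
\begin{multline*}
\int_0^1\Bigl[\tbinom m2\tbinom{m-2}k2y\varphi^k+\tbinom m2\tbinom{m-2}{k-1}2y(1-y)\varphi^{k-1}+m\tbinom{m-1}k\varphi^k\Bigr]dy\\
=\frac m{2^k}\Bigl[\tfrac12\tbinom{m-1}{k+1}+\tbinom{m-1}k\Bigr].
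\end{multline*}
This gives the last line of $\Phi$.

\emph{The remainder.} Active circuits with at least three elements occur with probability $O(\beta^n)$. Apart from these, Lemma~\ref{lem:class} shows that $\omega'=\tilde\omega$ unless $x_a=x_b$ for some $0\le a<b\le m$, or a family of at most three forms with $\rho\le1/2$ holds.

Each of these events says that all columns lie in a set $D\subseteq\{0,1\}^m$. This set contains $0$, depends on boundedly many coordinates, and has density at most $1/2$. Any further restriction on boundedly many coordinates lowers the density by a constant factor. So up to probability $O(\beta^n)$ only the sets $D$ of density exactly $1/2$ occur, no two occur together, and the forms and active circuits that hold are those forced by $D$. Thus
\[
\E(\omega'-\tilde\omega)=2^{-n}\sum_D\delta(D)+O(\beta^n),
\]
where $\delta(D)$ is the resulting value of $\omega'-\tilde\omega$.

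Put $y_0=0$. A nonzero linear function vanishing on half of the cube is a multiple of some $y_a-y_b$. Suppose that $D$ is not of the form $\{y_a=y_b\}$. Then $D$ forces no circuit. Nor does it force a form involving a coordinate $i\ge1$ on which $D$ does not depend, since the rest of that form would vanish on $D$. So $\delta(D)$ depends only on the isomorphism type of $D$, and these sets contribute a polynomial in $m$.

If $D=\{y_a=y_b\}$, then $\omega'=0$ and $\tilde\omega$ is \eqref{eq:star} with all $k_i=2$. This equals $\frac1{2m-1}$ if $a=0$, and $\frac4{2m-1}-\frac1{m-1}$ otherwise. The sum over $a<b$ is $m/2$, again a polynomial. \qed

\begin{remark}[Infinitely many rates]\label{rem:inf}
Fix $k$. The part of $\tilde\omega$ coming from stars with more than $k$ forms is polynomially bounded, and it vanishes unless a star with $k+1$ forms holds. So truncating the last sum in $\Phi$ at $k$ leaves an error $n^{O(1)}(\frac12+2^{-k-2})^n$. Every rate $\frac12+2^{-k-1}$ therefore occurs in the asymptotics of $R_n$. In particular, no finite sum of terms $P_i(n)\beta_i^n$ attains the accuracy of Theorem~\ref{thm:first}.
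\end{remark}

\begin{remark}[A check on the coefficients]
For fixed $m$, the same computation gives the terms of $m!\,2^{-mn}b_m$ with rate above $1/2$. For $m=4$ it gives
\[
\Phi=1-9\bigl(\tfrac34\bigr)^n+\tfrac{31}2\bigl(\tfrac58\bigr)^n+\tfrac{33}2\bigl(\tfrac9{16}\bigr)^n.
\]
This agrees with the formula $48b_4=2\cdot16^n-18\cdot12^n+31\cdot10^n+33\cdot9^n-\cdots$ found by computer in \cite{CS}.
\end{remark}

\end{document}
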